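# Extension of twisted pluricanonical forms from hypersurfaces of compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$, and let $Z=\{T=0\}$ be a smooth hypersurface. We write line bundles additively. A *psh weight* is the weight $\varphi$ of a singular metric $e^{-\varphi}$ with semipositive curvature, and $\mathcal I(\varphi)$ is its multiplier ideal.

**Theorem A.** *Let $L_1,\dots,L_m$ be line bundles on $X$ with psh weights $\varphi_j$ that are not identically $-\infty$ on any component of $Z$. Assume one of the following.*

*(a) For some $\delta>0$, every $L_j-\delta Z$ is pseudoeffective.*

*(b) $m\ge2$, and $K_X+tZ$ is pseudoeffective for some $t<1$.*

*Then every $\sigma\in H^0(Z,mK_Z+\sum L_j)$ lying in the integral closure of $\mathcal I(\varphi_1|_Z)\cdots\mathcal I(\varphi_m|_Z)$ extends to a section of $m(K_X+Z)+\sum L_j$ on $X$.*

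For example, if $X$ is not uniruled and $m\geq 2$, extension holds for every smooth hypersurface, with no relation between the $L_j$ and $Z$.

The proof also answers a question of Cao and Păun [CP, §4].

**Theorem B.** *Let $\gamma$ be a real $(1,1)$-class containing a closed positive current with trivial multiplier ideal, and suppose $\alpha=c_1(K_X)+\gamma$ is pseudoeffective. Let $R_\varepsilon$ be a positive current with minimal singularities in $\alpha+\varepsilon\omega$. Then for every prime divisor $F$ over $X$, the generic Lelong numbers satisfy*
$$\nu_F(R_0)=\lim_{\varepsilon\downarrow0}\nu_F(R_\varepsilon).$$
*In particular, the same holds for the Lelong number at every point.*

### Previous results

Varolin [V], generalizing Takayama, treats projective $X$ with $L_1=\dots=L_{m-1}=E$ and $L_m=E+B$. He requires a metric $e^{-\varphi_Z}$ on $\mathcal O(Z)$ that restricts to $Z$, makes $T$ bounded, and has curvature dominated by a multiple of that of the given metrics. His multiplier ideals also involve $\varphi_Z$. Chi, Wang and Wang [CWW] allow different $L_j$ and products of multiplier ideals, again for projective $X$ and with such an auxiliary metric.

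Demailly, Hacon and Păun [DHP] prove plt extension under a support hypothesis. Cao and Păun [CP], building on [OAI], prove dlt extension for sufficiently divisible $m$ when $K+\Delta$ is nef and $K+(1-\delta)\Delta$ is pseudoeffective. They also prove the projective counterpart of Theorem B for klt divisors. These results all assume projectivity. They allow fractional boundaries, and Theorem A does not contain them.

In the Kähler setting, extension theorems for $m=1$ are known [CDM]. For $m\ge2$, Li, Păun, Wang and Zhou [LPWZ] proved Siu's conjecture on plurigenera of smooth Kähler families, and [LW], [HL] give logarithmic versions. These results extend sections from a fibre of a family.

### What is new

To my knowledge, Theorem A is new in three respects.

1. It holds on every compact Kähler manifold, with nontrivial normal bundle and arbitrary singular metrics.
2. Even for projective $X$, it removes the auxiliary metric $\varphi_Z$ from both hypothesis and conclusion. Condition (a) is numerical and does not involve the $\varphi_j$.
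3. Under (b), the $L_j$ need not dominate $Z$ at all. There is no nefness, bigness, support or divisibility assumption.

The restrictions in (a) and (b) cannot simply be dropped. Part (b) fails for $m=1$ (an ample curve in an abelian surface) and for $t=1$ (two points in $\mathbb P^1$), with all $L_j$ trivial. In (a) the condition is needed for every $j$: take a point in $\mathbb P^1$, $L_1=\mathcal O$ and $L_2=\mathcal O(1)$.

The last example also shows that hypothesis (P) of [V] must be imposed on $\varphi_E$ as well as on $\varphi_E+\varphi_B$, which is how the proof there uses it. With that reading, Varolin's theorem is a special case of Theorem A(a).

### Method

There is no ample bundle on $X$ with which to start Siu's induction. We use instead the Kähler minimal model program from the preprint of Hacon and Xie [HX], applied to perturbations $\alpha+\varepsilon\omega$. An integrality argument (Lemma 4) shows that $\sigma$ survives this program. A gap estimate for Monge–Ampère potentials (Proposition 2) then lets $\varepsilon$ tend to $0$.

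Combining [HX] with entropy convexity and orthogonality is an idea that also appears in [LPWZ]. Deducing extension from the Lelong numbers of a minimal metric follows [DHP], [OAI] and [CP]. No form of abundance is used.

## 2. Tools and reductions

We normalize by $dd^c\log|f|^2=[f=0]$ and $\nu_G(\log|f|^2)=\operatorname{ord}_Gf$. The log discrepancy of a prime divisor $G$ over $X$ is $A(G)$. For an ideal $\mathfrak a$, we write $|\mathfrak a|^2=\sum|f_i|^2$ with local generators $f_i$. For a real class, psh weights mean $\theta$-psh functions for a fixed smooth representative $\theta$.

**(T1) Openness** [GZ]. If $f$ is holomorphic, $\Phi$ is psh and $|f|^2e^{-\Phi}$ is locally integrable, then it is locally in $L^p$ for some $p>1$. By Hölder and Skoda, $|f|^2e^{-\Phi-b\Phi'}$ is then locally integrable for any psh $\Phi'$ and small $b>0$.

**(T2) Approximation** [D92]. On a relatively compact set, a psh weight $\varphi$ is the $L^1$ limit of weights $\varphi^{(k)}\ge\varphi$, smooth off their poles, with
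$$\varphi^{(k)}=\tfrac1k\log|\mathcal I(k\varphi)|^2+O(1),\qquad dd^c\varphi^{(k)}\ge-\varepsilon_k\omega,\qquad 0<\varepsilon_k\to0.$$
Thus $e^{k(\varphi^{(k)}-\varphi)}$ is locally integrable, and $\nu_G(\varphi)-A(G)/k\le\nu_G(\varphi^{(k)})\le\nu_G(\varphi)$.

**(T3)** If $u,v$ are psh and $e^{u-v}$ is locally integrable, then $\nu_G(v)-\nu_G(u)\le A(G)$. This follows from Jensen's inequality on small tubes around $G$. The inequality is strict when $u=\log|f|^2$.

**(T4) Ohsawa–Takegoshi** [D00]. On a Stein manifold, let $u$ and $\varphi_Z$ be smooth weights on $L$ and $\mathcal O(Z)$. Let $0<\delta\le1$. Suppose $u$ and $u-\delta\varphi_Z$ are psh and $\rho=\delta(\log|T|^2-\varphi_Z)\le-2$. Then each section $s$ of $K_Z+L$ has an extension with
$$\int|\tilde s|^2e^{-u}|T|^{-2}\rho^{-2}\le C(\delta)\int_Z|s|^2e^{-u}.$$
In a coordinate ball, $u$ may be any psh function and $|T|^{-2}\rho^{-2}$ may be replaced by $|T|^{\eta-2}$, for any $\eta>0$. We also use the usual version for smooth fibres of a bounded holomorphic map on a ball.

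**(T5) Kähler MMP** [HX, Theorem 1.5]. Let $X'$ be a compact Kähler manifold, $\Delta$ a simple normal crossing (snc) divisor with coefficients in $[0,1)$, and $\beta$ a Kähler class. If $K_{X'}+\Delta+\beta$ is pseudoeffective, a finite sequence of negative divisorial contractions and flips makes it nef. The spaces that occur are normal, Kähler and strongly $\mathbb Q$-factorial, meaning that every rank one reflexive sheaf is a $\mathbb Q$-line bundle. Coefficients equal to $1$ are also allowed, since a small part of $\Delta$ can be absorbed into $\beta$.

**(T6) Negativity.** Let $q:Y\to X'$ be a bimeromorphic morphism from a compact Kähler manifold to a normal space, and let $D$ be a real divisor on $Y$.

(i) If $-D$ is $q$-nef and $q_*D\ge0$, then $D\ge0$ [HX, §2.2].

(ii) Let $R$ be a closed positive current in a class $q^*\theta+\{D\}$. If $\nu_G(R)\ge\operatorname{ord}_GD$ for all non-exceptional prime divisors $G$, then $R\ge[D]$.

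For (ii), note that the potentials of $R-[D]$ descend to psh functions off a set of codimension two in $X'$. These extend by normality.

### Reductions

In the setting of Theorem A, put
$$\varphi=\tfrac1m\textstyle\sum\varphi_j,\qquad \chi=\varphi+\log|T|^2,\qquad \alpha=K_X+Z+\tfrac1m\sum L_j,\qquad I_j=\mathcal I(\varphi_j|_Z).$$
The proof splits according to the following condition.

> **(S)** There is a psh weight $W$ on $\alpha$ such that the volume form $e^{W-\chi}$ has $L^p$ density for some $p>1$.

Hypothesis (b) implies (S): add $(1-t)\log|T|^2+\varphi$ to a psh weight on $K_X+tZ$.

Under (a), we may take $\delta\le1$. Choose weights $\varphi_j'$ on $L_j$ with $\varphi'_j-\delta\log|T|^2$ psh. Replacing $\varphi_j$ by $\max(\varphi_j,\varphi_j')$ does not change $\varphi_j|_Z$. So we assume $\varphi_j'\le\varphi_j$, and we put $\varphi'=\frac1m\sum\varphi_j'$.

It suffices to treat connected $Z$ and $\sigma\neq0$, assuming either (a), or (S) with $m\ge2$, provided the extension vanishes on every prime divisor $G\ne Z$ with $\nu_G(\varphi)\ge1$. Indeed, write $Z=Z_1+Z_2$ with $Z_1$ a component. Replace $(Z,L_j,\varphi_j)$ by $(Z_1,L_j+Z_2,\varphi_j+\log|T_2|^2)$, and change $\varphi'_j$ likewise. This preserves $\alpha$ and $\chi$, and it gives an extension of $\sigma|_{Z_1}$ vanishing on $Z_2$. Then sum over the components.

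Put $\psi=\frac1m\log|\sigma|^2$. Locally $e^{\psi-\varphi}\le C\prod(|I_j|^2e^{-\varphi_j})^{1/m}$. By (T1) and Hölder, there is $\kappa>0$ such that
$$|\sigma|^2e^{-(1+2\kappa)((m-1)\psi+\varphi)}\in L^1_{\rm loc}(Z).\tag{1}$$

## 3. An extension lemma

Let $g:X\to B$ be a holomorphic map to a manifold, possibly a point. Let $U'\Subset U$ be coordinate balls in $B$, and put $M=g^{-1}(U)$ and $M'=g^{-1}(U')$. Let $L$ be a line bundle on $M$ with psh weights $\Phi'\le\Phi$ such that $\Phi'-\delta\log|T|^2$ is psh, where $0<\delta\le1$.

Fix $\sigma\in H^0(Z\cap M,K_Z+L)$ and $\kappa>0$, and set $\eta=\kappa\delta/3$. Call a local holomorphic extension $s$ of $\sigma$ *admissible* if
$$|s|^2|T|^{2\eta-2}e^{-(1+\kappa)\Phi}\in L^1_{\rm loc}.$$
Away from $Z$, the zero section is admissible. Since $\eta<\kappa$, Hölder's inequality gives $(s-s')/T\in\mathcal I(\Phi)$ for any two admissible extensions.

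**Lemma 1.** *If admissible extensions exist near every point, then $\sigma$ has an extension $S$ on $M'$ such that $(S-s)/T\in\mathcal I(\Phi)$ for every admissible $s$.*

*Proof.* We use approximate solutions of $\bar\partial$, as in [CDM]. Cover $\overline{M'}$ by finitely many balls $B_i$, with admissible $s_i$ defined near $\overline{B_i}$. Using a partition of unity, put $f=\sum\theta_is_i/T$. Then $f-s_i/T$ and $\bar\partial f$ are smooth combinations of sections of $\mathcal I(\Phi)$. Put $\rho=\Phi'-\Phi$. By (T1), we can fix $0<b<1$ with
$$\int_{M'}|\bar\partial f|^2e^{-\Phi-2b\rho}<\infty.$$

*Regularization.* Take the approximants (T2) of $\Phi$ and $\Phi'$, and multiply their differences from a fixed smooth weight by $k/(k-1)$. Call the resulting weights $\Phi_k$ and $\Phi_k'$. Their curvatures are at least $-\varepsilon_k\omega$ with $\varepsilon_k\to0$, and we may assume they converge almost everywhere.

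Hölder's inequality gives $\mathcal I(\Phi_k)\subset\mathcal I(\Phi)$. Each $\rho_k=\Phi_k'-\Phi_k$ is bounded above, because $\mathcal I(k\Phi')\subset\mathcal I(k\Phi)$. Locally, and uniformly for large $k$,
$$\tfrac k{k-1}\Phi-C\le\Phi_k\le C,\qquad \Phi_k'\le\tfrac\delta2\log|T|^2+C.$$
Fix $t>0$. On $\{\rho_k\ge-t-1\}$ we have $|T|^{-2\eta}\le C_te^{-(2\eta/\delta)\Phi_k}$. Since $2\eta/\delta<\kappa$, admissibility gives, uniformly for large $k$,
$$\int_{M'\cap\{\rho_k\ge-t-1\}}|f|^2e^{-\Phi_k}\le C_t.\tag{2}$$

*Approximate solution.* Let $\xi$ be a cutoff equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Off the poles, set
$$v=\bar\partial\big(\xi(\rho_k+t)f\big),\qquad\Psi=\Phi_k+b\log(1+e^{\rho_k+t}).$$
The form $\Theta=dd^c\Psi+2\varepsilon_k\omega$ dominates $\varepsilon_k\omega$. Where $-1\le\rho_k+t\le0$, it also dominates a fixed positive multiple of $d\rho_k\wedge d^c\rho_k$.

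The complement of the poles in $M'$ has a complete Kähler metric, which we may take to dominate $\Theta$. The $L^2$ existence theorem with error term [D16, §3] therefore gives $v=\bar\partial u+v'$ with
$$\int|u|^2e^{-\Psi}+\varepsilon_k^{-1}\int|v'|_\omega^2e^{-\Psi}\le C\int|v|^2_\Theta e^{-\Psi}<\infty.$$
By (2),
$$\int|v'|^2e^{-\Psi}\le C\int_{\{\rho_k\le-t\}}|\bar\partial f|^2e^{-\Phi_k}+C_t\varepsilon_k.$$
By (T1) and dominated convergence, the right side is at most $Ce^{-2bt}$ for $k=k(t)$ large.

Put $f'=(1-\xi(\rho_k+t))f+u$. It is square integrable against $e^{-\Phi_k}$, so the equation $\bar\partial f'=\bar\partial f-v'$ holds across the poles. On each Stein set $B_i\cap M'$, solve $\bar\partial a_i=v'$ by Hörmander's theorem with weight $\Psi+|z|^2$. Since $\Psi\le bt+C$, we get $\int|a_i|^2\le Ce^{-bt}$.

*Conclusion.* The sections $c_i=f-s_i/T-f'-a_i$ are holomorphic and lie in $\mathcal I(\Phi_k)\subset\mathcal I(\Phi)$. They satisfy
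$$c_i-c_j=(s_j-s_i)/T+a_j-a_i.$$
Letting $t\to\infty$ shows that the cocycle $(s_j-s_i)/T$ is a limit of coboundaries with values in $(K_X+L)\otimes\mathcal I(\Phi)$. Coherent cohomology on the holomorphically convex manifold $M'$ is Hausdorff (see [CDM]). So this cocycle is itself a coboundary $c_i-c_j$, and $S=s_i+Tc_i$ is the required extension. ∎

## 4. A gap estimate for Monge–Ampère potentials

On a compact Kähler manifold $(Y,\Omega)$ of dimension $n$, write $\Omega_v=\Omega+dd^cv$ and $\mathrm{MA}(v)=\Omega_v^n/\int\Omega^n$. Let $E$ be the Monge–Ampère energy, normalized by $E(0)=0$ and $E(v+1)=E(v)+1$. We refer to [GZe] for standard pluripotential theory, including Kołodziej's continuous solutions for $L^p$ densities.

**Proposition 2.** *Given $n$ and $a,c,\Lambda>0$, there is $d_0>0$ with the following property. Let $\mu$ be a probability measure on $Y$ with $L^p$ density for some $p>1$, and let $U$ be a bounded solution of $\mathrm{MA}(U)=\mu$. Assume:*

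1. *$\operatorname{Ric}\mu=R_2-R_1$, where the $R_i$ are closed positive currents and $n\int R_1\wedge\Omega^{n-1}\le\Lambda\int\Omega^n$.*
2. *The integrals $\int e^{-cy}d\mu$ are bounded as $y$ ranges over $\Omega$-psh functions with $\sup y=0$.*

*Then every $\Omega$-psh function $w$ with $\int e^{-aw}d\mu=\infty$ satisfies $\int|w-U|\,d\mu\ge d_0$.*

The constant $d_0$ does not depend on $Y$, on the volume of $\Omega$, or on the bound in 2.

*Proof.* Put $w_t=\max(U,w+t)$. For bounded $\Omega$-psh $v$, let $H(v)\ge0$ be the entropy of $\mathrm{MA}(v)$ relative to $\mu$, and define
$$J_t(v)=E(v)-E(U)+\int(w_t-v)\,\mathrm{MA}(v),$$
$$E_R(v)=\frac1{\int\Omega^n}\sum_{j=0}^{n-1}\int v\,R\wedge\Omega_v^j\wedge\Omega^{n-1-j}.$$
Concavity of $E$ gives
$$J_t(v)\ge\int(w_t-U)\,\mathrm{MA}(v)\ge0.\tag{3}$$
The functional $E_{R_1}$ is increasing, and $E_{R_1}(v+s)\le E_{R_1}(v)+\Lambda s$ for $s\geq0$.

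*Step 1: convexity.* We claim that $J_t(u_t)$ and $(H+E_{R_1})(u_t)$ are convex in $t$ along any weak geodesic $u_t$ with bounded endpoints.

The function $E(u_t)$ is affine. Regard $t$ as the real part of a complex variable, so that $\Omega_u^{n+1}=0$ on the product. Then $dd^c$ of $\int(w_t-u_t)\mathrm{MA}(u_t)$ is a positive multiple of the fibre integral of $\Omega_{w_t}\wedge\Omega_u^n\ge0$. Likewise $dd^cE_{R_2}(u_t)$ is a positive multiple of the fibre integral of $R_2\wedge\Omega_u^n\geq 0$. Both functions are continuous up to the endpoints, since $u_t$ is uniformly Lipschitz in $t$.

Chen's formula for the K-energy $\mathcal M$ reads
$$H+E_{R_1}=\mathcal M-\bar S E+E_{R_2}+\text{const},$$
where $\bar S$ is a constant. Passing from a smooth reference measure to $\mu$ in this formula is an integration by parts. It is legitimate because the log density of $\mu$ is a difference of quasi-psh functions, and such functions are integrable against Monge–Ampère measures of bounded potentials. Finally, $\mathcal M$ is convex along $u_t$ by [BB] and [BDL, Theorem 1.2]. This proves the claim.

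*Step 2: a distant endpoint.* Put
$$\lambda=8a,\qquad b=\max(1,8a/c),\qquad\beta=b^{-n}/(2n+2).$$
Since $\int e^{-aw}d\mu=\infty$, there are arbitrarily large $\tau$ for which $A_\tau=\{w+\tau\le U\}$ has $\mu(A_\tau)\ge e^{-2a\tau}$. We consider only such $\tau$, and $O(1)$ denotes terms bounded independently of $\tau$. By Jensen's inequality, the $\mu$-average of any function $h$ over $A_\tau$ satisfies
$$\operatorname{av}(h)\le2a\tau+\log\int e^hd\mu.\tag{4}$$

Let $u$ be the continuous solution of
$$\mathrm{MA}(u)=e^{\lambda(u-w_\tau)}\mu.$$
The comparison principle gives $U\le u\le U+\tau+O(1)$. Applying (4) to $\lambda(u-w_\tau)$ gives $\operatorname{av}(u)\le\tau/4+O(1)$.

Choose $C$, independent of $\tau$, with $x=u-\tau-C\le0$. Following a device from [DDL], let $y$ be the largest $\Omega$-psh function below $bx$. Apply (4) to $c(\sup y-y)$ and use hypothesis 2:
$$\sup y\le b\operatorname{av}(x)+2a\tau/c+O(1)\le-b\tau/2+O(1).$$
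Hence $x\le-\tau/2+O(1)$ on the contact set $K=\{y=bx\}$.

The measure $\mathrm{MA}(y)$ is carried by $K$. The $\Omega$-psh functions $y/b\le x$ agree on $K$, so
$$\mathrm{MA}(x)(K)\ge\mathrm{MA}(y/b)(K)\ge b^{-n}.$$
As $x\le0$, it follows that $E(x)\le\frac1{n+1}\int x\,\mathrm{MA}(x)\le-\beta\tau+O(1)$. The equation for $u$ now gives
$$\lambda^{-1}H(u)+J_\tau(u)=E(u)-E(U)\le(1-\beta)\tau+O(1).\tag{5}$$
Both terms on the left are nonnegative.

*Step 3: time one.* Let $u_t$, $0\le t\le\tau$, be the geodesic from $U$ to $u$. Then $u_t\ge U$. Put $d=\int|w-U|\,d\mu$. We have $H(U)=0$ and $J_0(U)\le d$. Step 1 and (5) give, as $\tau\to\infty$,
$$H(u_1)\le\lambda+\Lambda+o(1),\qquad J_1(u_1)\le d+1-\beta+o(1).$$
Let $h=\min(1,(U-w)_+)$. Since $w_1-U\ge1-h$, inequality (3) yields $\int h\,\mathrm{MA}(u_1)\ge\beta-d-o(1)$. For $s>0$, the entropy inequality gives
$$s\int h\,\mathrm{MA}(u_1)\le H(u_1)+\log\int e^{sh}d\mu\le H(u_1)+e^sd.$$
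Take $s=(\lambda+\Lambda+1)/\beta$ and let $\tau\to\infty$. We obtain $d\ge1/(s+e^s)$. ∎

## 5. Minimal models and minimal singularities

In this section $Z$ is connected or empty. The weight $\varphi$ is a psh weight on any real class, with $\varphi|_Z\not\equiv-\infty$ if $Z\neq\emptyset$. We put $\chi=\varphi+\log|T|^2$ and $\alpha=K_X+\{dd^c\chi\}$, and we assume (S). By (T3),
$$\nu_G(W)\ge\nu_G(\chi)-A(G)+(1-1/p)\quad\text{for all }G.\tag{6}$$

### The models

Let $\pi:X_k\to X$ be a log resolution of $\mathcal I(k\varphi)$ and $Z$, and let $Z_k$ be the strict transform of $Z$. Write $\pi^*dd^c\varphi^{(k)}=[D']+\beta'$, where $\beta'$ has bounded potentials. The class of $\beta'+\varepsilon_k\pi^*\omega$ is nef. Put
$$D=D'+\pi^*Z-Z_k-K_{X_k/X}.$$

Fix any $\zeta$ with $0<\zeta\le(1-1/p)/(2k)$. Define an snc divisor $\Delta$ by giving each $\pi$-exceptional prime divisor the coefficient $1-\zeta$, and each other prime divisor $G$ the coefficient $\min(\operatorname{ord}_GD,1-\zeta)$. Choose an exceptional divisor $E_0\ge0$, with coefficients at most $\zeta$, such that $\varepsilon_k\pi^*\omega-E_0$ is a Kähler class.

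Then $\beta=\beta'+2\varepsilon_k\pi^*\omega-E_0$ is a Kähler class, and
$$\alpha_k:=K_{X_k}+Z_k+\Delta+\beta=\pi^*(\alpha+2\varepsilon_k\omega)-N^0,\qquad N^0=D-\Delta+E_0.$$
For each prime divisor $G$ on $X_k$, either $G$ is not exceptional and $\operatorname{ord}_GN^0=0$, or
$$\operatorname{ord}_GN^0\le\nu_G(\chi)-A(G)+2\zeta.\tag{7}$$
By (6), $\pi^*dd^cW\ge[N^0]$. So $\alpha_k$ is pseudoeffective and (T5) applies.

Let $X^+$ be any stage of this program, with transformed class $\alpha^+$. Choose a Kähler log resolution $Y$ dominating $X_k$ and $X^+$, with maps $h:Y\to X$ and $q:Y\to X^+$. Then
$$h^*(\alpha+2\varepsilon_k\omega)=P+N,\qquad P=q^*\alpha^+,\tag{8}$$
where $N$ is the pullback of $N^0$ plus an effective $q$-exceptional divisor $N^{\rm ex}$. Every prime divisor on $Y$ that is not $q$-exceptional is a divisor on $X_k$.

At the last stage we write $N_k$ for $N$, and also for its pullbacks to higher models. At that stage $P$ is nef, so $N_k\ge0$ by (T6)(i) applied to $h$. By (T6)(ii), $h^*dd^cW\ge[N_k]$, so $P$ is big. Since $(X_k,Z_k+\Delta)$ is log canonical, (T2) gives
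$$\operatorname{ord}_GN_k\ge\operatorname{ord}_G(D-\Delta)\ge\nu_G(\chi)-(1+1/k)A(G)\quad\text{for all }G\text{ over }X.\tag{9}$$

**Proposition 3.** *Let $V_{\min}$ be a psh weight on $\alpha$ with minimal singularities. For every prime divisor $F$ over $X$,*
$$\nu_F(V_{\min})\le\liminf_k\operatorname{ord}_FN_k.$$

*Proof.* Pass to a subsequence realizing the lower limit. Normalize $W$ so that $\mu=e^{W-\chi}$ is a probability measure. For each $k$, choose $Y$ so that it contains $F$ and is obtained from $X$ by blow-ups. The measure $\mu$ also has $L^p$ density on $Y$.

*The Ricci bound.* Let $\Xi$ be the $q$-exceptional part of $N_k+K_{Y/X}$. On $Y$ we have $\operatorname{Ric}\mu=R_2-R_1$, where
$$R_1=h^*dd^cW-[N_k]+[\Xi],\qquad R_2=h^*dd^c\chi-[N_k+K_{Y/X}-\Xi].$$
We saw above that $R_1\geq0$, and $R_2\ge0$ follows from (7). Since $P^{n-1}\cdot\Xi=0$,
$$\{R_1\}\cdot P^{n-1}=(P-2\varepsilon_kh^*\omega)\cdot P^{n-1}\le P^n.$$

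Choose a Kähler form $\omega_Y$, a divisor $E_1\ge0$ and a function $\ell_1$ with $h^*\omega+dd^c\ell_1=\omega_Y+[E_1]$. Let $\Omega$ be a Kähler form in $P+s\{\omega_Y\}$. Since $P^n>0$, we can take $0<s<1/k$ so small that hypothesis 1 of Proposition 2 holds with $\Lambda=n+1$, and also $s\int|\ell_1|\,d\mu<1/k$.

*Passing to $X$.* Fix a smooth form $\theta\in\alpha$, and view weights on $\alpha$ as functions. Put $\theta_k=\theta+(2\varepsilon_k+s)\omega$, and choose $\ell$ with
$$h^*\theta_k+dd^c\ell=\Omega+[N_k+sE_1].$$
If $y$ is $\Omega$-psh, then $y+\ell$ descends to a $\theta_k$-psh function on $X$. The uniform Skoda theorem on $X$ and Hölder's inequality therefore give hypothesis 2, with $c$ independent of $k$.

Solve $\mathrm{MA}(U_k)=\mu$, normalized by $\sup(U_k+\ell)=0$. Along a subsequence, $U_k+\ell$ converges to a $\theta$-psh function $V$. The convergence holds in every $L^r(X)$ with $r<\infty$, hence in $L^1(\mu)$. By (9) and upper semicontinuity of Lelong numbers,
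$$\nu_G(V)\ge\nu_G(\chi)-A(G)\quad\text{for all }G.$$

*Applying the gap estimate.* Put $V_k=(1-\frac1k)V+\frac1kW$. By (6), (7), the choice of $\zeta$ and (T6)(ii), we have $h^*(\theta+dd^cV_k)\ge[N_k]$. Thus
$$w_k=V_k+s\ell_1-\ell$$
is $\Omega$-psh. Moreover,
$$\nu_F(w_k)=\nu_F(V_k)-\operatorname{ord}_FN_k,\qquad\int|w_k-U_k|\,d\mu\to0.$$

Suppose $\nu_F(V)>\lim\operatorname{ord}_FN_k$. Then $\nu_F(w_k)\ge\delta_0>0$ for large $k$. Fix $a$ with $a\delta_0>A(F)+\nu_F(W)$. By (T3), $\int e^{-aw_k}d\mu=\infty$ for all large $k$, which contradicts Proposition 2. Hence $\nu_F(V_{\min})\le\nu_F(V)\le\lim\operatorname{ord}_FN_k$. ∎

**Proof of Theorem B.** Take $Z=\emptyset$, and let $\chi$ be a weight of the given current. By (T1), $e^{-\chi}\in L^p_{\rm loc}$ for some $p>1$, so (S) holds with $W=V_{\min}$. By (T3) and (7), $N^0\le0$. Then (T6)(ii) gives $h^*R_{2\varepsilon_k}\ge[N_k]$. Proposition 3 yields $\nu_F(R_0)\le\lim\nu_F(R_\varepsilon)$. The reverse inequality holds because $R_0+\varepsilon\omega$ is a positive current in $\alpha+\varepsilon\omega$. ∎

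## 6. Proof of Theorem A when (S) holds

We use the models of §5, with one more condition on $\zeta$. For a prime divisor $G\ne Z_k$ on $X_k$, put
$$n_j(G)=\lfloor\nu_G(\varphi_j)\rfloor+\operatorname{ord}_GT-A(G)+1.$$
The average of the $n_j(G)$ is strictly larger than $\nu_G(\chi)-A(G)$, and it is nonnegative if $G$ is not exceptional. The support of $N^0$ lies in a finite set of divisors independent of $\zeta$. So by (7) we may take $\zeta$ so small that
$$\operatorname{ord}_GN^0\le\tfrac1m\textstyle\sum_jn_j(G)\quad\text{for all }G\ne Z_k.\tag{10}$$

**Lemma 4.** *The program does not contract $Z$. At every stage, on the strict transform $Z_Y$ of $Z$,*
$$N|_{Z_Y}\le\tfrac1m\operatorname{div}(h^*\sigma).\tag{11}$$

*Proof.* Consider a stage at which $Z$ still has a strict transform $Z^+\subset X^+$. Write
$$K_Y+Z_Y=h^*(K_X+Z)+\Theta=q^*(K_{X^+}+Z^+)+\Theta^+.$$

*The singularities along $Z^+$.* Let $K_Y+Z_Y+\Delta_Y$ be the pullback of $K_{X_k}+Z_k+\Delta$. All coefficients of $\Delta_Y$ are less than $1$. Over $X^+$, the divisor $\Theta^++\Delta_Y-N^{\rm ex}$ is numerically equivalent to the pullback of $-\beta$, and its pushforward is effective. By (T6)(i), $\Theta^+\ge-\Delta_Y$. Hence $(X^+,Z^+)$ is plt, and $Z^+$ is normal.

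Let $C\subset Z_Y$ be a prime divisor that is not exceptional over $Z^+$. We use the structure of plt pairs in codimension two [K, Proposition 16.6]. At a general point of $q(C)$, the space $X^+$ has a transverse cyclic quotient singularity of some order $r\ge1$. The $r$-th reflexive power of every rank one reflexive sheaf is invertible there, and
$$\operatorname{ord}_C(\Theta^+|_{Z_Y})=-1+1/r.$$

*Integrality.* Let $Q_j$ be the $\mathbb Q$-line bundle on $X^+$ obtained by transforming the line bundle
$$K_{X_k}+Z_k+\pi^*L_j-\textstyle\sum_G\lfloor\nu_G(\varphi_j)\rfloor G.$$
Then $h^*(K_X+Z+L_j)=q^*Q_j+D_j$ for a $\mathbb Q$-divisor $D_j$ not containing $Z_Y$. It has coefficient $n_j(G)$ at each $G\ne Z_Y$ that is not $q$-exceptional. By the previous paragraph,
$$c_j:=\operatorname{ord}_C(D_j|_{Z_Y})\in\tfrac1r\mathbb Z.$$

The class $h^*L_j$ is a pullback from $X^+$ plus the divisor $D_j+\Theta-\Theta^+$. This divisor has coefficient $\lfloor\nu_G(\varphi_j)\rfloor$ at each $G$ that is not $q$-exceptional. By (T6)(ii),
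$$h^*dd^c\varphi_j\ge[D_j+\Theta-\Theta^+].$$
Restrict to $Z_Y$ and take Lelong numbers along $C$. We have $\operatorname{ord}_C(\Theta|_{Z_Y})=A_Z(C)-1$, where $A_Z$ is the log discrepancy over $Z$. Using (T3), we obtain
$$c_j\le\nu_C(\varphi_j|_Z)-A_Z(C)+\tfrac1r<\operatorname{ord}_CI_j+\tfrac1r.$$
Since $c_j\in\frac1r\mathbb Z$, this forces $c_j\le\operatorname{ord}_CI_j$. Therefore $\sum c_j\le\operatorname{ord}_C\sigma$.

*Conclusion.* Over $X^+$, the divisor $\frac1m\sum D_j-N$ is numerically equivalent to $-2\varepsilon_kh^*\omega$. It is effective by (10) and (T6)(i). Consequently the divisor
$$\Gamma=\tfrac1m\operatorname{div}(h^*\sigma)-N|_{Z_Y}$$
has effective pushforward to $Z^+$. By (8), $\Gamma\equiv(P-2\varepsilon_kh^*\omega)|_{Z_Y}$. Applying (T6)(i) to $Z_Y\to Z^+$ gives $\Gamma\ge0$, which is (11).

It follows that $P$ is nonnegative on every curve of $Z_Y$ not contained in $\operatorname{Supp}\Gamma$. If the next step contracted $Z^+$, then $Z^+$ would be covered by $\alpha^+$-negative curves, which is impossible. The lemma follows by induction on the steps. ∎

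Write $V=V_{\min}$ and $\mathfrak a_l=\mathcal I(lV)$.

**Lemma 5.** *For every $l\geq1$, locally on $Z$ we have $\psi\le\frac1l\log|\mathfrak a_l|^2+O(1)$.*

*Proof.* Since $\operatorname{ord}_ZN_k=0$, Proposition 3 gives $\nu_Z(V)=0$. Thus $\mathfrak a_l\mathcal O_Z\ne0$. Resolve this ideal and $\sigma$ by blowing up smooth centres in $Z$, and blow up the same centres in $X$. Let $C$ be a component of the resulting snc divisor on the strict transform of $Z$. We must show that $\operatorname{ord}_C(\mathfrak a_l\mathcal O_Z)\le\frac lm\operatorname{ord}_C\sigma$.

Blow up $C$ in the ambient manifold $i$ times, each time viewing $C$ inside the strict transform of $Z$. Let $X'$ be the result and $F_i$ the last exceptional divisor. Then $F_i$ meets the strict transform of $Z$ transversally along $C$. For every holomorphic function $f$,
$$\operatorname{ord}_{F_i}f\ge\min\big(i,\operatorname{ord}_C(f|_Z)\big).$$

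Take $Y$ to dominate $X'$. Since $-N_k$ is nef over $X$, (T6)(i) shows that $N_k$ dominates the pullback of its pushforward to $X'$. That pushforward dominates $(\operatorname{ord}_{F_i}N_k)F_i$. By (11), $\operatorname{ord}_{F_i}N_k\le\frac1m\operatorname{ord}_C\sigma$. Now (T2) and Proposition 3 give
$$\min\big(i,\operatorname{ord}_C(\mathfrak a_l\mathcal O_Z)\big)\le\operatorname{ord}_{F_i}\mathfrak a_l\le l\,\nu_{F_i}(V)\le\tfrac lm\operatorname{ord}_C\sigma.$$
Let $i\to\infty$. ∎

We now apply Lemma 1 on $X$, with
$$L=(m-1)(K_X+Z)+\textstyle\sum L_j,\qquad\Phi=(m-1)V+\varphi.$$
Under (a), take $\Phi'=(m-1)V+\varphi'$. Otherwise $m\ge2$; normalize so that $W\le V$ and take $\Phi'=(m-1)W+\varphi$. By (6), $\nu_Z(W)>0$, so a suitable $\delta$ exists in both cases. Take $\kappa$ from (1).

It remains to find admissible local extensions. Put $V_l=\frac1l\log|\mathfrak a_l|^2$ and $\Phi_l=(m-1)V_l+\varphi$. By Lemma 5, (1) and (T4), $\sigma$ has local extensions $s$ with
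$$|s|^2|T|^{\eta-2}e^{-(1+2\kappa)\Phi_l}\in L^1_{\rm loc}.$$
Hence $|s|^2|T|^{2\eta-2}e^{-(1+\kappa)\Phi_l}$ lies in $L^r_{\rm loc}$ for some $r>1$ independent of $l$. Since $e^{l(V_l-V)}$ is locally integrable, Hölder's inequality shows that $s$ is admissible when $l$ is large.

Lemma 1 gives an extension $S$. Off $Z$ it lies in $\mathcal I(\Phi)\subset\mathcal I(\varphi)$, so it has the vanishing required in §2. This proves Theorem A whenever (S) holds, and in particular it proves part (b).

## 7. Proof of Theorem A(a) in general

The maximal rationally connected fibration of $X$ has a smooth Kähler model $g:X'\to B$ that is a projective morphism [CH]. Its base is not uniruled [GHS], so $K_B$ is pseudoeffective [Ou]. We may take the strict transform of $Z$ in $X'$ to be smooth.

Hypothesis (a) passes to $X'$. So does the ideal condition, by change of variables, when $\sigma$ is pulled back as a twisted pluricanonical form. An extension on $X'$ descends to $X$ by Hartogs' theorem. We may therefore assume $X'=X$.

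We construct extensions locally over $B$, and then show that either they glue or (S) holds. If $X$ is projective, we can take $B$ to be a point, and Steps 1 and 2 prove (a) without the minimal model program.

Let $U$ be a small ball centred at a point of $g(Z)$, and let $M=g^{-1}(U)$. Put $\rho_j=\varphi_j'-\varphi_j-2$ and $\rho=\frac1m\sum\rho_j$.

**Step 1: an estimate.** Let $u$ be a psh weight on a line bundle $L$ over $M$. We claim that every section $s$ of $K_Z+L_j+L$ for which the right side below is finite has an extension with
$$\int_M|\tilde s|^2e^{-u-\varphi_j}|T|^{-2}\rho_j^{-2}\le C(\delta)\int_{Z\cap M}|s|^2e^{-u-\varphi_j}.\tag{12}$$
This is a variant of the estimates in [V] and [DHP].

Remove a general relatively very ample divisor $H$, chosen so that $\varphi_j'$ is not identically $-\infty$ on any component of $H$. On a Stein exhaustion of $M\setminus H$, approximate $u$, $\varphi_j$ and $\varphi_j''=\varphi_j'-\delta\log|T|^2$ from above by smooth psh weights. Replace the approximant of $\varphi_j$ by its regularized maximum with the resulting approximant of $\varphi_j'$. Then (T4) applies to the approximants, with $\varphi_Z=(\varphi_j-\varphi_j''+2)/\delta$.

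The resulting estimates bound $\int|\tilde s|^2(1+|\varphi_j'|)^{-2}$ locally. By Cauchy–Schwarz they bound $\int|\tilde s|$ locally. Montel's theorem and Fatou's lemma give (12) on $M\setminus H$.

By Hölder, the limit is locally in $L^r$ for all $r<2$, so it has at most a simple pole along $H$. The averages of $|\varphi_j'|$ over shrinking tubes around a general point of $H$ are bounded. By Jensen's inequality, a pole would make $\int|\tilde s|^2(1+|\varphi_j'|)^{-2}$ infinite. This proves (12).

**Step 2: local extension.** We use Păun's tower [P], with products of ideals as in [CWW]. Choose a sufficiently ample line bundle $\mathcal A$ near $\overline M$, generated by finitely many sections $\tilde s_i^{(0)}$ with restrictions $s_i^{(0)}$ to $Z$. We also require that, for $1\le r<m$, finitely many sections $s_i^{(r)}$ generate
$$(\mathcal A+rK_Z+L_1+\dots+L_r)\otimes I_1\cdots I_r.$$
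Put $s_i^{(km+r)}=\sigma^ks_i^{(r)}$. The ratio $\sum_i|s_i^{(N)}|^2/\sum_i|s_i^{(N-1)}|^2$ depends only on $N$ modulo $m$. It is locally at most $C|I_j|^2$, where $j\equiv N \pmod m$.

Using (12), extend the $s_i^{(N)}$ inductively with the weights $u_{N-1}=\log\sum_i|\tilde s_i^{(N-1)}|^2$. Then, uniformly in $N$,
$$\int_Me^{u_N-u_{N-1}-\varphi_j}|T|^{-2}\rho_j^{-2}\le C.$$
The weights $V_k=(u_{km}-u_0)/(km)$ on $\alpha$ satisfy $V_k|_Z=\psi$ and $dd^cV_k\ge-dd^cu_0/(km)$. Hölder's inequality and the arithmetic–geometric mean inequality give $\int_Me^{V_k-\chi}\rho^{-2}\le C$.

By Jensen's inequality and the submean property, the $V_k$ are locally uniformly bounded above. A subsequence converges to a psh weight $V$ with
$$V|_Z\ge\psi,\qquad\int_Me^{V-\chi}\rho^{-2}<\infty.\tag{13}$$
Put $\Phi=(m-1)V+\varphi$ and $\Phi'=(m-1)V+\varphi'$. By (1) and (T4), admissible local extensions exist. Lemma 1 extends $\sigma$ over a smaller ball. Over balls disjoint from $g(Z)$ we take the zero section.

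**Step 3: gluing.** If these local extensions agree on overlaps, they define the required global extension.

Suppose instead that two of them have a nonzero difference $S_0$. On the overlap, let $V$ be the maximum of the corresponding weights, or the only such weight if one of the balls misses $g(Z)$. Put $\Phi=(m-1)V+\varphi$. Then (13) still holds, and admissible extensions remain admissible. So $S_0/T\in\mathcal I(\Phi)$. We have
$$|S_0|^{2/m}e^{-\chi}=\Big(|S_0/T|^2e^{-\Phi}|\rho|^{2m-2}\Big)^{1/m}\Big(e^{V-\chi}\rho^{-2}\Big)^{1-1/m}.$$
This is locally integrable by (T1), (13) and Hölder's inequality. By Fubini, for $y$ in a set of positive measure in $B$, the fibre $X_y$ carries a nonzero section $s$ of $m\alpha|_{X_y}$ with $\int_{X_y}|s|^{2/m}e^{-\chi}<\infty$.

We now use the positivity of the relative $m$-Bergman metric, due to Berndtsson and Păun (see [PT, Theorem 4.2.2]). It gives a psh weight $W_0$ on $\alpha-g^*K_B$, defined on all of $X$, such that on almost every fibre
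$$e^{W_0}=\sup\Big\{|s|^{2/m}:\ \int_{X_y}|s|^{2/m}e^{-\chi}\le1\Big\}.$$

Put $\Phi_0=(m-1)W_0+\chi$. Each $s$ in this supremum satisfies $\int_{X_y}|s|^2e^{-\Phi_0}\le1$. By Ohsawa–Takegoshi, $s$ extends from $X_y$ to any small coordinate ball in $X$, with $L^2(e^{-\Phi_0})$ norm bounded independently of $y$ and $s$. On a smaller ball, the Bergman kernel of $\Phi_0$ is at most $C|\mathcal I(\Phi_0)|^2$. Thus $e^{mW_0}\le C|\mathcal I(\Phi_0)|^2$, that is,
$$e^{W_0-\chi}\le C\,|\mathcal I(\Phi_0)|^2e^{-\Phi_0}.$$
By (T1), the right side is locally in $L^p$ for some $p>1$. Adding to $W_0$ the pullback of a psh weight on $K_B$ gives a weight $W$ satisfying (S). Section 6 then provides the extension. This completes the proof of Theorem A. ∎
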